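\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\mo}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\C}{\mathbb C}
\newcommand{\ha}{\mathbf A}
\newcommand{\hb}{\mathbf B}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
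\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\aj}{aj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Strange duality for stability conditions of global dimension at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushleft}\textbf{Abstract:}
We prove a strange duality theorem for moduli spaces of semistable objects in an admissible subcategory of the derived category of a smooth projective variety. The main assumptions are that the stability condition has global dimension at most two and that the two orthogonal classes satisfy an inequality on Euler characteristics. The duality map is inverted by a residue on a Quot space, and no Verlinde formula is needed. We verify the inequality, in an explicit range and in all ranks, on every surface with nef anticanonical class. The theorem contains strange duality for curves. It applies to weak del Pezzo, rational elliptic and elliptic ruled surfaces and, under further hypotheses, to all four kinds of surfaces with numerically trivial canonical class.
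\end{flushleft}

\section{Introduction.}
Let $X$ be a smooth complex projective variety, and let $M$ and $N$ be moduli spaces of semistable objects of classes $v$ and $w$ with $\chi(v,w)=0$. In good cases the pairs $(E,Q)$ with $\RHom(E,Q)\neq0$ are cut out by a section $\theta$ of a product $\lambda_w\boxtimes\lambda_v$ of determinant line bundles. Strange duality predicts that the induced map
\begin{equation}\label{sd}
D:H^0(M,\lambda_w)^\vee\to H^0(N,\lambda_v)
\end{equation}
is an isomorphism. Le Potier conjectured this on $\mathbb P^2$. The most studied pair consists of $c^r_n=r[\mo_X]-n[\mo_{pt}]$ and the class $u=(0,L,\chi=0)$ of one-dimensional sheaves. In \cite{Y0} Yuan considers this pair on simply connected surfaces, and bounds $h^0(M(u),\lambda_{c^r_n})$ from above when the curves in $|L|$ have genus at most two.

For curves the duality was proved by Belkale \cite{Bel} and Marian--Oprea \cite{MO1}. They obtain independent sections from a finite set of subbundles and compare their number with the Verlinde formula. There is a parallel count for quivers \cite{DSW}, and Bertram, Goller and Johnson \cite{BGJ} proposed the same method for del Pezzo surfaces. On $\mathbb P^2$ the duality for $(c^r_n,u)$ is known for $\deg L\leq3$ and for $n=r,r+1$, and one of the two transposed maps is always injective \cite{Dan,Abe,Y2}. Other cases on rational surfaces are in \cite{GY,Y1}. Large families of cases on generic K3 and abelian surfaces were obtained by specializing to elliptic surfaces \cite{MO2,BMOY}. Each of these proofs uses the particular geometry of $X$.

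We give a proof that does not. Let $\cC\subset D^b(X)$ be an admissible subcategory, and let $\sigma=(Z,\cP)$ be a Bridgeland stability condition on $\cC$ with $Z(v)=1$ and $Z(w)=i$. Let $M$ and $N$ be the stacks of semistable objects of classes $v,w$ and phases $0,\hf$. They have Abel--Jacobi maps $\alpha,\beta$ to an abelian variety $J$, which is $\Pic^0$ for a curve and $\Pic^0\times\Alb$ for a surface. If $J\neq0$, then $D$ is a map of vector bundles on $J$, as in \cite{Po}. Its fibre at a general point $b=\beta(Q)$ is
\[H^0(M,\det\RHom(-,Q)^{-1})^\vee\to H^0(\beta^{-1}(b),\lambda_v).\]
Our assumptions are the following.

\medskip
$(\ha_1)$ $\Ext^k(E,F)=0$ if $k\geq2$ and $E,F$ are semistable with $\phi(E)<\phi(F)$.

$(\ha_2)$ If $y,y'$ are numerical classes of objects of $\cP[0,\hf]$ and $y+y'=v+w$, then $\chi(y,y')<0$ unless $Z(y)\in\{0,1,i,1+i\}$.

$(\ha_3)$ The locus $\{(E,Q):\Ext^1(Q,E)\neq0\}\subset M\times N$ dominates $J\times N$ and $M\times J$.
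\medskip

The first says that $\sigma$ has global dimension at most two. The third is automatic if $\chi(w,v)<0$ and $\alpha,\beta$ are surjective. We also ask $(M,N)$ to be \emph{regular} in the sense of Section 2. For $J=0$ this holds whenever both stacks are normal, irreducible, of the expected dimension, and contain stable objects.

\begin{thm}\label{thmone}
If $(M,N)$ is regular and $(\ha_1)$, $(\ha_2)$, $(\ha_3)$ hold, then $D$ is an isomorphism.
\end{thm}

Now let $X$ be a surface with canonical class $K$ such that $-K$ is nef. Write $\Delta=c_1^2-2\rk\cdot\ch_2$ and $v^2=-\chi(v,v)$. Let $v,w$ have ranks $r_v>0$, $r_w\geq0$, with $\chi(v,w)=0$ and $v^2,w^2>0$. We assume:

\medskip
$(\hb_1)$ $\delta=r_vc_1(w)-r_wc_1(v)$ is ample.

$(\hb_2)$ $\Delta$ is negative definite on $\{x:\chi(v,x)=\chi(x,w)=0\}$.
\medskip

\noindent Then there is a divisorial stability condition $\sigma_0$ with central charge
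\[Z_0(x)=\frac{\chi(v,x)}{\chi(v,v)}+i\,\frac{\chi(x,w)}{\chi(w,w)}.\]

\begin{thm}\label{thmtwo}
Let $-K$ be nef and let $v,w$ satisfy $(\hb_1)$ and $(\hb_2)$. Then every $\sigma$ near $\sigma_0$ satisfies $(\ha_1)$ and $(\ha_2)$. If $\sigma$ is moreover generic and $M,N$ are nonempty, then $D$ is an isomorphism in each of the following cases.

$(1)$ $K$ is not numerically trivial.

$(2)$ $X$ is K3 or abelian, and $v,w$ are primitive with $v^2,w^2\geq6$.

$(3)$ $X$ is Enriques or bielliptic, $v$ and $w$ are arbitrary multiples of primitive classes of square at least $6$, and $M,N$ are connected and contain $\sigma_0$-stable objects.
\end{thm}

For the pair $(c^r_n,u)$ we can return to moduli spaces of sheaves. Let $M(u)^\circ$ be the closure in $M(u)$ of the sheaves with integral support, with its reduced structure.

\begin{thm}\label{thmthree}
Let $X$ be a rational surface with $-K$ nef. Let $L$ be ample, with an integral curve in $|L|$ and $K.L\leq-2$. Let $H$ be a generic polarization near $L$. For all $r\geq1$ and all $n$ with
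\begin{equation}\label{bound}
\frac nr>1+\frac18\Big(\frac{(K.L)^2}{L^2}-K^2\Big),
\end{equation}
the strange duality map $H^0(M_H(c^r_n),\lambda_u)^\vee\to H^0(M(u)^\circ,\lambda_{c^r_n})$ is an isomorphism.
\end{thm}

\begin{rem}\label{explicit}
For $r_w>0$ put $\Delta_v=\Delta(v)/2r_v^2$, $\Delta_w=\Delta(w)/2r_w^2$, $\eta=\chi(\mo_X)-K^2/8$ and $h=\delta/r_vr_w-K/2$. By the proof of Lemma \ref{signs}, $(\hb_2)$ means
\[\Delta_v,\Delta_w>\eta,\qquad4(\Delta_v-\eta)(\Delta_w-\eta)>(\chi(\mo_X)-K.h/2)^2.\]
Since $h^2/2=\Delta_v+\Delta_w-\eta$, this holds once $\Delta_v$ and $\Delta_w$ exceed a constant depending only on $X$ and the direction of $h$. The ranks play no role. We prove nothing outside this range, nor for surfaces on which $-K$ is not nef. Connectedness is a hypothesis in case $(3)$. By \cite{NY,Nu} it can be tested on moduli of sheaves, where it holds for positive rank and large discriminant \cite{OG}.
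\end{rem}

The idea is to view $D$ as a Lagrange interpolation problem. Suppose that $J=0$ and that an object $V$ of class $v+w$ has finitely many reduced quotients $Q_j$ of class $w$, with kernels $E_j$. Then $\theta(E_j,Q_k)=0$ for $j\neq k$, and one hopes that
\[t(Q)=\sum_j\frac{\theta(E_j,Q)\,t(Q_j)}{\theta(E_j,Q_j)}\qquad\text{for all }t\in H^0(N,\lambda_v).\]
This is clear if $Q$ is one of the $Q_j$. But the sum is a Grothendieck trace, so it is a regular function of $V$, and it is constant as $V$ moves in a complete family. We can therefore move $V$ until it has $Q$ as a quotient.

In Section 3 we prove the trace formula without any finiteness assumption. Section 4 deals with unstable kernels, and this is where $(\ha_2)$ enters. Theorems \ref{thmone}, \ref{thmtwo} and \ref{thmthree} are proved in Sections 5, 6 and 7.

\section{Notations.}
The classes $v,w$ are taken in $K_0(\cC)$ modulo algebraic equivalence. For families $x,y$ of objects we put
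\[\Theta(x,y)=\det\RHom(x,y)^{-1},\]
and extend this biadditively to formal differences. If $\RHom(x,y)$ has rank zero and amplitude $[0,1]$, then the determinant of its differential is a section $\theta$ of $\Theta(x,y)$. We write $\theta_Q=\theta(-,Q)$.

Stability conditions are numerical and have the support property. In Theorem \ref{thmone} we ask that $Z$ take values in $\mathbb Q[i]$, and that $\sigma$ and its derived dual be stability conditions over $\operatorname{Spec}\C$ in the sense of \cite[\S21]{BLM}. This holds for slope stability on curves and for rational divisorial stability conditions on surfaces. We use the following consequences \cite[\S\S11, 21]{BLM}, \cite{AHH}.
\begin{itemize}
\item The objects of $\cP(I)$, for an interval $I\subset(-\hf,\hf]$, form an open substack of the stack of all objects. In a family, Harder--Narasimhan filtrations exist generically and their polygons are upper semicontinuous.
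\item The semistable objects of a given class form a stack of finite type with a proper good moduli space.
\item Quot spaces for the heart $\cA=\cP(-\hf,\hf]$ satisfy the valuative criterion of properness.
\end{itemize}
By the support property, objects of $\cA$ of bounded mass form a bounded family. By $(\ha_1)$ we have $\Ext^{\geq3}=0$ on $\cA$. Hence the derived stacks of objects and of short exact sequences in $\cA$ are quasi-smooth. We write $\cM,\cN$ for the derived stacks with truncations $M,N$.

We call a stack \emph{complete} if it is normal, irreducible, of finite type, and has a proper good moduli space. A \emph{Jacobian} of $\cC$ consists of an abelian variety $J$, a biextension line bundle $\Pi$ on $J\times J$ identifying $J$ with its dual, and a homomorphism $\aj$ from algebraically trivial classes to $J$ which is algebraic in families. We require:

\medskip
(J1) $\Theta(x,y)\simeq\Pi(\aj x,\aj y)$ on $S\times S'$, for families $x,y$ of algebraically trivial classes over complete stacks $S,S'$.

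(J2) The restriction of $\Pi^{-1}$ to the diagonal is nef.

(J3) There is a family $\rho$ of algebraically trivial classes over a smooth projective variety $R$, containing $0$, such that $\aj:R\to J$ is surjective with connected fibres.

\begin{lemma}
If $X$ has no odd rational cohomology, then $J=0$ is a Jacobian of $\cC$. For $\cC=D^b(X)$, a Jacobian is given by $\Pic^0(X)$ if $X$ is a curve, and by $\Pic^0(X)\times\Alb(X)$ if $X$ is a surface with $-K$ nef.
\end{lemma}
\begin{proof}
Choose members $x_0,y_0$ of the two families. Stabilizers act trivially on $\Theta(x-x_0,y-y_0)$, since both arguments are numerically trivial. This line bundle thus descends to a divisorial correspondence between the good moduli spaces. It is determined by the component of its first Chern class in $H^1\otimes H^1$, which Grothendieck--Riemann--Roch computes. Once we identify it with the pull back of $\Pi$, (J1) follows by joining $x_0$ and $y_0$ to $0$ through projective curves.

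In the first case the component vanishes. For a curve, with $\aj=\det$, it is the class of the Poincar\'e bundle, and $\Pi^{-1}$ is twice the theta class on the diagonal. Take $R=J$.

For a surface view $\Alb(X)$ as the dual of $\Pic^0(X)$, and put $\aj x=(\det x,\det R\Gamma(x\otimes-))$. On $H_1$ this map is given by the K\"unneth components $x_k\in H^1(S)\otimes H^k(X)$ of $\ch(x)\td(X)$, for $k=1,3$. The component we need is
\[\int_X\big(x_1y_3-x_3y_1-\hf Kx_1y_1\big).\]
This form on $H^1(X)\oplus H^3(X)$ is a Hodge class. It is integral by Wu's formula and unimodular by Poincar\'e duality, so it defines $\Pi$. On the diagonal $\Pi^{-1}$ has class $\hf\int_XKx_1^2$, which is nef because $-K$ is. The Albanese map of $X$ is surjective with connected fibres, so we can take $R=\Pic^0(X)\times X$.
\end{proof}

Throughout, $\cC$ is assumed to have a Jacobian. Fix $E_0\in M$ and $Q_0\in N$, and set
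\[\alpha(E)=\aj(E-E_0),\quad\beta(x)=\aj(x-Q_0),\quad\lambda_w=\Theta(-,Q_0),\quad\lambda_v=\Theta(E_0,-).\]
For $E\in M$ and $x$ in a complete family of class $w$, (J1) gives
\begin{equation}\label{box}
\Theta(E,x)\simeq\lambda_w(E)\otimes\lambda_v(x)\otimes\Pi(\alpha(E),\beta(x)).
\end{equation}
Put $\cV=\alpha_*\lambda_w$ and $\cW=\beta_*\lambda_v$. We say that $(M,N)$ is \emph{regular} if the following hold for $M$, and likewise for $N$. Here $P$ is any nef line bundle on $J$.

\medskip
(R1) $M$ is normal and irreducible, and contains a stable object.

(R2) $H^k(M,\pi_j(\mo_\cM)\otimes\lambda_w\otimes\alpha^*P)=0$ for $j,k\geq1$.

(R3) $\cV$ is locally free and $H^k(J,\cV\otimes P)=0$ for $k\geq1$.
\medskip

\noindent Condition (R2) is empty if $M$ has the expected dimension, and (R3) is empty if $J=0$. Let $\widehat\cV$ be the vector bundle on $J$ with fibre $H^0(J,\cV\otimes\Pi(-,b))$ at $b$. By $(\ha_1)$ the section $\theta$ is defined on $M\times N$. By (\ref{box}) it is an element of $H^0(J,\widehat\cV\otimes\cW)$, that is, a map
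\[D:\widehat\cV^\vee\to\cW.\]

\section{An interpolation formula on Quot spaces.}
Let $T$ be a scheme of finite type. Let $V$ be a family over $T$ of objects of $\cP[0,\hf)$ of class $v+w$, and let $x$ be any family over $T$ of class $w$. Denote by $p:\cQ\to T$ the derived Quot space of exact sequences
\[0\to E'\to V\to Q'\to0\]
in $\cA$ with $Q'$ of class $w$. Since $Z(w)=i$, every such $Q'$ is semistable of phase $\hf$. So $\cQ$ is open in the total space of $\RHom(V,Q')$ over $\cN\times T$, and $p$ is proper.

The kernel $E'$ may be unstable, but it lies in $\cP(-\hf,\hf)$. By $(\ha_1)$ the complexes $\RHom(V,Q)$ and $\RHom(E',Q)$ have amplitude $[0,1]$ for every $Q\in N$. The relative tangent complex of $p$ is $\RHom(E',Q')$, so $p$ is quasi-smooth of relative virtual dimension zero. Thus $\omega_p=p^!\mo_T$ is a line bundle, and there is a trace $\tr:Rp_*\omega_p\to\mo_T$ compatible with base change \cite[\S6.4]{Lu}.

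Let $\omega_\cN$ be the dualizing complex of $\cN$, shifted to be a line bundle. Its restriction to $N$ is the determinant $\Theta(Q',Q')^{-1}$ of the cotangent complex. The map $\cQ\to\cN\times T$ has relative dualizing line bundle $\Theta(V,Q')$. Indeed it is open in a base change of a map between smooth stacks, the one that forgets a nowhere zero section of a two-term complex. Define on $\cN\times T$
\[\cL_{x,V}=\Theta(V,Q')\otimes\omega_\cN\otimes\Theta(V-Q',x)^{-1}.\]
Then we have
\begin{equation}\label{omega}
\omega_p\simeq\Theta(E',x)\otimes\cL_{x,V},\qquad\cL_{x,V}|_{N\times T}\simeq\Theta(V-Q',Q'-x).
\end{equation}
In particular, for $Q\in N$ the fibre of $\cL_{Q,V}$ at $Q'=Q$ is canonically $\C$.

\begin{prop}\label{interp}
Let $T$ be a point and let $Q\in N$ be a quotient of $V$ in $\cA$. Then for all $t\in H^0(\cN,\cL_{Q,V})$,
\[\tr\big(\theta(E',Q)\,t(Q')\big)=\pm t(Q),\]
with a sign independent of $t$.
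\end{prop}
\begin{proof}
Let $z\in\cQ$ be the given quotient and $E$ its kernel. The composite $E'\to V\to Q$ is a section $\epsilon$ of the complex $\RHom(E',Q)$ on $\cQ$. It vanishes at a closed point only if $E'\subset E$. As $E'$ and $E$ have the same class, this happens only at $z$. The derivative of $\epsilon$ at $z$ is, up to sign, the identification of the tangent complex with $\RHom(E,Q)$.

Consider the derived stack $\mathcal T$ of perfect complexes of rank zero and amplitude $[0,1]$ together with a section. It has smooth charts
\[\{(d,\epsilon)\in\operatorname{Mat}_{k\times k}\times\C^k:d\epsilon=0\}.\]
These $k$ equations form a regular sequence, so $\mathcal T$ is classical. By Cramer's rule $\theta=\det d$ is killed by all $\epsilon_j$. Hence it lifts uniquely to a class $\tilde\theta$ in $H^0$ with supports in $\{\epsilon=0\}$. To compute this class, use the Koszul algebra $\C[d,\epsilon][h_1,\dots,h_k]$ with $\partial h=d\epsilon$. Its local cohomology along $\epsilon=0$ is the complex
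\[H^k_{(\epsilon)}(\C[d,\epsilon])[-k]\otimes\Lambda(h_1,\dots,h_k).\]
The transformation law for generalized fractions, applied to the sequences $\epsilon$ and $d\epsilon$, gives
\begin{equation}\label{socle}
\tilde\theta=\pm\frac{h_1\cdots h_k}{\epsilon_1\cdots\epsilon_k}.
\end{equation}

Pull $\tilde\theta$ back along $\cQ\to\mathcal T$. We obtain a lift of $\theta(E',Q)$ to cohomology with supports in $z$, so the trace can be computed on the completion at $z$. Take minimal models there for $\mo_\cQ$ and for $\RHom(E',Q)$, so that $k=\dim\Hom(E,Q)$. The section $\epsilon$ consists of functions $\epsilon_j$ and elements $h_j$ of degree $-1$ with $\partial h=d\epsilon$. Its derivative is an isomorphism, so the $\epsilon_j$ and $h_j$ are coordinates. The completed structure sheaf is therefore $\C[[\epsilon]][h]$, and (\ref{socle}) holds in it.

In these coordinates the trace takes the coefficient of $h_1\cdots h_k$ and then the residue in $\epsilon$. At $z$, the frame of $\omega_p$ given by the coordinates agrees up to sign with the frame of $\Theta(E,Q)$ used in (\ref{socle}), by our description of the derivative. So the trace is the residue of $\pm t\,\mathrm d\epsilon_1\cdots\mathrm d\epsilon_k/\epsilon_1\cdots\epsilon_k$, which is $\pm t(Q)$.
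\end{proof}

\section{Extending sections over the unstable strata.}
We now show that sections on $\cM$ can be evaluated on the kernels $E'$. Every $E\in\cA$ sits in a canonical sequence
\[0\to E_+\to E\to E_-\to0,\qquad E_+\in\cP(0,\hf],\quad E_-\in\cP(-\hf,0].\]
An object of class $v$ is semistable exactly when $E_+=0$. Let $\cK$ be the monoid of numerical classes of objects of $\cP[0,\hf]$. Let $\cE$ consist of the objects $E\in\cP(-\hf,\hf)$ of class $v$ such that
\begin{equation}\label{cond}
[F]+w\in\cK\quad\text{for every quotient }F\text{ of }E\text{ in }\cA.
\end{equation}

\begin{lemma}\label{open}
$\cE$ is an open substack of finite type of the derived stack of objects. It contains $\cM$ and all the kernels $E'$ of Section 3. If $E\in\cE$, then $E_+\oplus E_-\in\cE$.
\end{lemma}
\begin{proof}
Taking $F=E_-$ in (\ref{cond}) gives $\im Z(E_+)\leq1$. This inequality bounds the mass of $E$, and it defines an open substack of finite type. Since $[F_+]\in\cK$, it is enough to test (\ref{cond}) on quotients with $\im Z(F)\leq0$. Such quotients and their kernels have bounded mass. They are therefore parametrized by finitely many proper Quot spaces, and $\cE$ is the complement of the images of some of these.

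Quotients of objects of $\cP[0,\hf]$ stay in $\cP[0,\hf]$, so $\cM\subset\cE$. If $F=E'/F'$, then $[F]+w=[V/F']\in\cK$, so $E'\in\cE$. Finally a quotient of $E_+\oplus E_-$ is an extension of a quotient of $E_-$ by a quotient of $E_+$. The former is a quotient of $E$, and the latter has its class in $\cK$.
\end{proof}

The next statement is a case of ``quantization commutes with reduction'', due to Teleman \cite{Te} and, for derived stacks, to Halpern-Leistner \cite[\S2.1]{HL}. We give the argument, since the exact weight is what matters here.

\begin{prop}\label{extend}
For every family $x$ of class $w$ over an affine scheme $T$ of finite type, restriction is an isomorphism
\[R\Gamma(\cE\times T,\Theta(-,x))\simeq R\Gamma(\cM\times T,\Theta(-,x)).\]
\end{prop}
\begin{proof}
Finitely many classes $y=[E_+]\neq0$ occur on $\cE$. Choose one for which $(\im Z(y),-\re Z(y))$ is lexicographically largest. Let $\iota:\cS\to\cE$ be the derived Quot space of subobjects $F\subset E$ of class $y$. It is proper. Now $E_+$ is the smallest subobject of $E$ maximizing $\im Z$, so the choice of $y$ forces $F=E_+$. As $\Hom(E_+,E_-)=0$, the map $\iota$ is a closed immersion, with normal complex $\nu=\RHom(E_+,E_-)[1]$. By Lemma \ref{open}, $\cS$ is the total space of $\RHom(E_-,E_+)[1]$ over the stack $\mathcal Z$ of pairs $(E_+,E_-)$ with $[E_+]=y$ and $E_+\oplus E_-\in\cE$.

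The local cohomology of $\mo_\cE$ along $\cS$ is exhausted by the infinitesimal neighbourhoods of $\cS$. The graded pieces are
\[\iota_*(\Sym^j\nu\otimes\iota^!\mo_\cE),\qquad j\geq0,\]
see \cite[Ch.~9, \S5]{GR}, and they are uniformly bounded below. Both $\cS$ and $\cE$ are quasi-smooth, hence Gorenstein. So $\iota^!\mo_\cE$ is a shifted line bundle, which on the truncation of $\cS$ is a shift of $\det\nu$.

Let $\mathbb G_m$ act with weight $1$ on $E_-$ and weight $0$ on $E_+$. It acts by central automorphisms on the points of $\mathcal Z$. The complex $\nu$ has weight $1$, and $\det\nu$ has weight $-\chi(E_+,E_-)$. The direct image of $\mo_\cS$ on $\mathcal Z$ has weights $\geq0$. The line bundle $\Theta(-,x)$ has weight $\chi(E_-,w)=-\chi(E_+,w)$. So after twisting by $\Theta(-,x)$, the direct image on $\mathcal Z\times T$ of every graded piece has weights at least
\[-\chi(E_+,E_-)-\chi(E_+,w)=-\chi(y,v+w-y).\]
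Both $y$ and $v+w-y$ lie in $\cK$, and $0<\re Z(y)<1$. By $(\ha_2)$ this number is positive. Hence there is no cohomology with supports in $\cS\times T$. Remove $\cS$ and repeat.
\end{proof}

\section{Inverting the strange duality map.}
Let $x,V$ be as in Section 3. We write
\[b=\beta(x),\qquad b'=\beta(Q'),\qquad c=\aj(V-E_0-Q_0).\]
When $x$ and $V$ vary over complete stacks, (\ref{omega}) and (J1) give
\begin{equation}\label{Lbox}
\cL_{x,V}(Q')\simeq\lambda_v(Q')\otimes\lambda_v(x)^{-1}\otimes\Pi(c-b',b'-b),\qquad Q'\in N.
\end{equation}
For fixed $b$ and $c$ the last factor is nef in $b'$, by (J2). Thus (R2) and the Postnikov tower show that sections of $\cL_{x,V}$ on $N\times T$ lift uniquely to $\cN\times T$, for $T$ affine. In the same way sections of $\Theta(-,x)$ on $M\times T$ lift uniquely to $\cM\times T$, and by Proposition \ref{extend} they extend uniquely to $\cE\times T$. Pull both back to $\cQ$, multiply, and take the trace. This defines a pairing
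\[\langle\ ,\ \rangle_{x,V}:H^0(M,\Theta(-,x))\otimes H^0(N,\cL_{x,V})\to\C,\]
which is algebraic in $(x,V)$ and commutes with base change.

\begin{lemma}\label{graded}
Let $Q\in N$ be a quotient of $V$, and let $V^{gr}$ be the direct sum of the Harder--Narasimhan factors of $V$. Then $\langle\theta_Q,t\rangle_{Q,V^{gr}}=\pm t(Q)$ for all $t$.
\end{lemma}
\begin{proof}
By $(\ha_1)$ the section $\theta_Q$ is defined on all of $\cE$, so it is the extension of its restriction to $M$. Proposition \ref{interp} then gives the formula for $V$. The Rees construction is a $\mathbb G_m$-equivariant family over $\mathbb A^1$ joining $V$ to $V^{gr}$. Along it the line bundle $\cL$ is equivariantly pulled back from $N$, because $\Theta$ is additive and $Q'-Q$ is numerically trivial. The pairing is thus an invariant function on $\mathbb A^1$, and so it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmone}]
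\emph{Step 1: a complete family of objects $V$.} By $(\ha_3)$ and (R1) there is a smooth irreducible variety $Y$ carrying nonsplit extensions
\[0\to E\to V\to Q\to0,\qquad E\in M,\quad Q\in N\text{ stable},\]
such that $(Q,c):Y\to N\times J$ is dominant. A nonzero subobject of $V$ in $\cP(\hf)$ would map isomorphically onto $Q$, so $V\in\cP[0,\hf)$. After shrinking $Y$, the Harder--Narasimhan factors of $V$ define a map from $Y$ to a product of stacks of semistable objects. Let $U$ be the normalization of the closure of its image. This is a complete stack, and the direct sum of the factors is a family over $U$ as in Section 3. The map lifts to $Y\to U$, $V\mapsto V^{gr}$. Let $U\to J'\to J$ be the Stein factorization of $c$. The variety $J'$ is integral, and it is finite and surjective over $J$.

\emph{Step 2: interpolation at every point.} Let $x=Q+\rho$ vary over $N\times R$, with $R$ as in (J3). Then $b:N\times R\to J$ is surjective with connected fibres, so $b_*\mo=\mo_J$. By (R3) and (J2) there is a vector bundle $\cG$ on $J\times J$ with fibres
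\[\cG_{b,c}=H^0\big(J,\ \cW(b')\otimes\Pi(c-b',b'-b)\big),\]
where $b'$ is the variable. Let $pr(b,c)=b$. Restriction to $b'=b$ is a map $\ev:\cG\to pr^*\cW$.

On the locus $x=Q'$, which is a copy of $N\times U$, both sides of (\ref{Lbox}) are canonically trivial. We scale the isomorphism (\ref{Lbox}) so that it respects these trivializations. The factors $\lambda_v(x)$ in (\ref{box}) and (\ref{Lbox}) cancel. So the pairing gives a map between the pull backs of $\cG$ and $pr^*\widehat\cV^\vee$ to $(N\times R)\times U$. By the projection formula it descends to a map
\[\psi':\cG\to pr^*\widehat\cV^\vee\qquad\text{on }J\times J'.\]

We claim that $D\circ\psi'=\pm\ev$. Since $\cW=\beta_*\lambda_v$, this is an equality between two maps from the pull back of $\cG$ to $\lambda_v$, on the integral stack $N\times J'$. At a point coming from $Y$ they send $t$ to $\langle\theta_Q,t\rangle_{Q,V^{gr}}$ and to $t(Q)$, so they agree up to sign by Lemma \ref{graded}. These points are dense, because $Y$ dominates $N\times J$ and $J'\to J$ is finite. The claim follows. The normalized trace of $J'\to J$ now gives a map $\psi:\cG\to pr^*\widehat\cV^\vee$ on $J\times J$ with
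\begin{equation}\label{factor}
D\circ\psi=\pm\ev.
\end{equation}

\emph{Step 3: integration over $c$.} Let $g=\dim J$. By (R3), $\cG$ is the full derived direct image of $\cW(b')\otimes\Pi(c-b',b'-b)$ along $b'$. Push this sheaf forward along $c$ instead. The direct image of the Poincar\'e bundle is the skyscraper at the origin in degree $g$, so we get $\cW$, placed on the diagonal $b'=b$ in degree $g$. The top direct image commutes with restriction to that diagonal. Hence
\[R^gpr_*(\ev):R^gpr_*\cG\to\cW\otimes H^g(J,\mo_J)\]
is an isomorphism. Applying $R^gpr_*$ to (\ref{factor}), we find that $D$ has a right inverse.

The derived dual replaces $(v,w)$ by $(w^\vee,v^\vee)$ and a phase $\phi$ by $\hf-\phi$, and it preserves all our assumptions. So $\cV$ is also a direct summand of $\widehat\cW^\vee$, where $\widehat\cW$ has fibres $H^0(J,\cW\otimes\Pi(a,-))$. By Serre duality and Fourier inversion,
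\[\rk\widehat\cV=h^0(\cV)\leq h^0(\widehat\cW^\vee)=h^g(\widehat\cW)=\rk\cW.\]
Therefore the surjection $D$ is an isomorphism.
\end{proof}

\section{Surfaces with nef anticanonical class.}
From now on $X$ is a surface with $-K$ nef, so $K^2\geq0$ and $\chi(\mo_X)\geq0$. A stability condition is \emph{divisorial} if, up to the action of $\widetilde{GL}{}_2^+(\mathbb R)$, it is one of the standard $\sigma_{B,\omega}$, with $\omega$ ample and $Z_{B,\omega}=-\int e^{-B-i\omega}\ch$. We refer to \cite{MS} for their basic properties. They form an open set. The form $\Delta$ is negative definite on $\ker Z$, so
\begin{equation}\label{kerpos}
\chi(e,e)=\chi(\mo_X)\rk(e)^2-\Delta(e)>0\qquad\text{for }0\neq e\in\ker Z.
\end{equation}
We call $\sigma$ \emph{generic} if the stable factors of semistable objects of class $v$ (resp.\ $w$) are numerically proportional to $v$ (resp.\ $w$). A generic $\sigma$ can be made rational without changing $M$ and $N$.

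The first part of the next lemma is due to Mozgovoy \cite[Theorem 7.7]{Moz}, after Li and Zhao \cite{LZ}. We include a proof because we also need the second part.

\begin{lemma}\label{bayer}
Let $\sigma$ be divisorial and $E$ stable. Then $\phi^+(E\otimes K)\leq\phi(E)$, so $(\ha_1)$ holds. Suppose that $K\not\equiv0$, and that $\rk E\neq0$ or $\pm c_1(E)$ is ample. Then the inequality is strict, so $\Ext^2(E,F)=0$ for all semistable $F$ of the same phase.
\end{lemma}
\begin{proof}
Let $\sigma=\sigma_{B,\omega}$ and $A=-K$. Write $e^{-B}\ch=(r,c,m)$ and put
\[q=(\omega.c)(A.c)-(\omega.A)\,rm.\]
The Hodge index theorem gives $2(\omega.c)(A.c)\geq(\omega.A)c^2$. So $q\geq0$ on slope semistable sheaves, by Bogomolov's inequality. It is also $\geq0$ on torsion sheaves, as $A$ is nef, and it is $\leq0$ on $\ker Z_{B,t\omega}$ for every $t>0$. The induction over the walls on the ray $t\to\infty$ in \cite[Theorem 3.5]{BMS} uses only these properties. It shows that $q\geq0$ on all stable objects.

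Let $Z_s=Z_{B-sA,\omega}$. At $s=0$ we compute
\[\im\big(\overline{Z_s}\,\tfrac d{ds}Z_s\big)=q+\hf(\omega.A)\,\omega^2r^2.\]
The same holds at every $s$, with $B-sA$ in place of $B$. Hence the phase of a stable object has nonnegative derivative. The function $s\mapsto\phi^+_s(E)$ is continuous and is piecewise the phase of a stable factor, so it is nondecreasing. Its value at $s=-1$ is $\phi^+(E\otimes K)$. Under the extra hypotheses its derivative at $s=0$ is positive. The statements on $\Ext$ follow by Serre duality.
\end{proof}

\begin{lemma}\label{signs}
Assume $(\hb_1)$ and $(\hb_2)$. Then $Z_0$ is the central charge of a divisorial stability condition $\sigma_0=(Z_0,\cP_0)$. For all $F\in\cP_0[0,\hf]$ we have $\chi(F,v)\leq0$ and $\chi(w,F)\leq0$.
\end{lemma}
\begin{proof}
The bilinear form $(x,y)=-\int\ch(x)^\vee\ch(y)$ of $\Delta$ is nondegenerate, with two positive directions. Call a pair $(a,b)$ of real classes with $\rk a>0$, $\rk b\geq0$ \emph{good} if it spans a positive definite plane and $\rk(a)c_1(b)-\rk(b)c_1(a)$ is ample. Such a pair is an oriented basis of the plane spanned by the real and imaginary parts of some $e^{B+i\omega}$. So $(a,-)+i(b,-)$ is the central charge of a divisorial stability condition, which we normalize by asking $\mo_{pt}[-1]$ to have phase in $[0,\hf)$.

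The good pairs with a given $b$ form a convex set on which $\im Z$ is constant. They therefore have the same $\cP(0,1]$ and $\cP(0)$, hence the same $\cP(\geq0)$. Likewise the good pairs with a given $a$ have the same $\cP(\leq\hf)$.

Put $a=v\td^\vee$, $a'=v\td$ and $b=w\td$, where $\td=\td(X)$. Then
\[(a,-)=-\chi(v,-),\qquad(a',-)=-\chi(-,v),\qquad(b,-)=-\chi(-,w).\]
The plane of $(a,b)$ is positive by $(\hb_2)$, and the divisor of this pair is $\delta-r_vr_wK$, which is ample. So $(a,b)$ is good, and after rescaling it gives $\sigma_0$. We have $a'=ae^{-K}$, so $(a',a')=(a,a)$. Using $\chi(v,w)=0$ we find
\begin{gather*}
(a,b)+(a',b)=-2r_vr_w\chi(\mo_X)\leq0,\\
(a,b)-(a',b)=K.(\delta-\hf r_vr_wK)\leq0.
\end{gather*}
Hence $|(a',b)|\leq|(a,b)|$. The divisor of $(a',b)$ is $\delta$, so this pair is good too. Let $\cP'$ be its slicing. Comparing it with $(a,b)$ and with $(a',be^{-K})$, we get
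\[\cP'(\geq0)=\cP_0(\geq0),\qquad\cP'(\leq\hf)=\cP_0(\leq\hf)\otimes K^{-1}.\]
By Lemma \ref{bayer}, tensoring by $K$ preserves $\cP_0(\leq\phi)$ for every $\phi$. By adjunction, tensoring by $K^{-1}$ preserves $\cP_0(\geq0)$. So for $F\in\cP_0[0,\hf]$, both $F$ and $F\otimes K^{-1}$ lie in $\cP'[0,\hf]$. This gives $\chi(F,v)\leq0$ and $\chi(w,F)=\chi(F\otimes K^{-1},w)\leq0$.
\end{proof}

\begin{prop}\label{ineq}
Assume $(\hb_1)$ and $(\hb_2)$. Then $(\ha_2)$ holds for $\sigma_0$ and for every $\sigma$ near $\sigma_0$.
\end{prop}
\begin{proof}
The objects occurring in $(\ha_2)$ for $\sigma$ have mass at most $2$. For $\sigma$ near $\sigma_0$, their Harder--Narasimhan factors for $\sigma_0$ have classes in a fixed finite set, and phases close to $[0,\hf]$. These phases then lie in $[0,\hf]$. So it suffices to treat $\sigma_0$. Write
\[y=sv+tw+e,\qquad y'=(1-s)v+(1-t)w-e,\]
with $e\in\ker Z_0$ and $0\leq s,t\leq1$. Put $\gamma=-\chi(w,v)=-K.\delta$. If $K\equiv0$, set $\xi=\zeta=0$. Otherwise $\gamma>0$, and we set
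\[\xi(x)=\frac{\chi(v,x)-\chi(x,v)}\gamma,\qquad\zeta(x)=\frac{\chi(x,w)-\chi(w,x)}\gamma.\]
In that case $\xi(v)=\zeta(w)=0$ and $\xi(w)=\zeta(v)=1$. The alternating form
\begin{equation}\label{alt}
\chi(x,x')-\chi(x',x)=-K.\big(\rk(x)c_1(x')-\rk(x')c_1(x)\big)
\end{equation}
has rank at most two, so it equals $\gamma(\zeta(x)\xi(x')-\xi(x)\zeta(x'))$. Hence the form
\[S(x,x')=\chi(x,x')+\gamma\,\xi(x)\zeta(x')\]
is symmetric. Moreover $S(v,-)=\chi(v,-)$ and $S(-,w)=\chi(-,w)$. Thus $\ker Z_0$ is the $S$-orthogonal complement of the negative definite plane spanned by $v$ and $w$.

The point class is $S$-isotropic, and $S(\mo_{pt},-)=\rk$. On classes of rank zero,
\[-S(x,x)=c_1^2+\kappa(K.c_1)^2\]
for a constant $\kappa\geq0$. As $K^2\geq0$, this form on divisors is nondegenerate for every $\kappa\geq0$, so it has one positive direction. Therefore $S$ is nondegenerate with exactly two negative directions, and it is positive definite on $\ker Z_0$. We have
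\begin{equation}\label{main}
\chi(y,y')=-s(1-s)v^2-t(1-t)w^2-S(e,e)-\gamma\,\xi(y)\zeta(y').
\end{equation}
If $\xi(y)\zeta(y')\geq0$, this is negative unless $e=0$ and $s,t\in\{0,1\}$. Two cases remain, both with $K\not\equiv0$, where $\xi(y)=t+\xi(e)$ and $\zeta(y')=1-s-\zeta(e)$.

Suppose $\xi(y)>0>\zeta(y')$. Then $0<-\zeta(y')\leq\zeta(e)$, so $e\neq0$. We have $\chi(w,y')=-(1-t)w^2-\gamma\zeta(y')$, and (\ref{main}) becomes
\[\chi(y,y')=-s(1-s)v^2+t\,\chi(w,y')-\big[S(e,e)+\gamma\,\xi(e)\zeta(y')\big].\]
The first two terms are $\leq0$ by Lemma \ref{signs}. If $\xi(e)\leq0$, the bracket is at least $S(e,e)>0$. If $\xi(e)>0$, it is at least $S(e,e)-\gamma\xi(e)\zeta(e)=\chi(e,e)$, which is positive by (\ref{kerpos}).

Suppose $\zeta(y')>0>\xi(y)$. Then $0<-\xi(y)\leq-\xi(e)$. We have $\chi(y,v)=-sv^2-\gamma\xi(y)$, and (\ref{main}) becomes
\[\chi(y,y')=(1-s)\chi(y,v)-t(1-t)w^2-\big[S(e,e)-\gamma\,\xi(y)\zeta(e)\big].\]
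Again the first two terms are $\leq0$. The bracket is at least $S(e,e)>0$ if $\zeta(e)\geq0$, and at least $\chi(e,e)>0$ if $\zeta(e)<0$.
\end{proof}

It remains to check regularity and $(\ha_3)$. The irreducibility in the next lemma comes from a $K$-theoretic form of Mukai's argument with the diagonal; compare \cite[\S4]{KLS}.

\begin{lemma}\label{smooth}
Let $K\not\equiv0$, assume $(\hb_1)$, and let $\sigma$ be divisorial and generic. If $M$ is nonempty, then $\cM=M$ is smooth and irreducible, and contains stable objects. The same holds for $N$.
\end{lemma}
\begin{proof}
By Lemma \ref{bayer} there is no $\Ext^2$ between the stable factors of objects of $M$, so $\cM=M$ is smooth. For $N$, note that $c_1(w)$ is ample when $r_w=0$. The extensions of semistable objects of classes $kv$ and $(1-k)v$ have codimension at least $k(1-k)v^2>0$. So stable objects are dense.

Let $E_1,E_2$ be stable objects in different components $M_1,M_2$. Let $\mathbb E$ be the universal object on $M_1$, and put $m=v^2+1$. For an object $x$ consider
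\[f(x)=\chi\Big(M_1,\ \Lambda^m\big(\RHom(x,\mathbb E)[1]\big)\otimes\big(\RHom(E_1,\mathbb E)^\vee\big)^{\otimes m}\Big),\]
where $\Lambda^m$ is the derived exterior power. It is finite because the good moduli space is proper. It depends only on the class of $x$ in $K_0$ and is constant in connected families. So $f(E_1)=f(E_2)$.

Now $\RHom(E_2,\mathbb E)[1]$ is a vector bundle of rank $m-1$, so $f(E_2)=0$. The complex $\RHom(E_1,\mathbb E)[1]$ is such a bundle away from the point $E_1$. Near that point it is $[\mo\to\mo^m]$, given by a system of local coordinates on the moduli space. Its $m$-th exterior power is the Koszul resolution of the point, with scalar automorphisms acting with weight $m$. Hence $f(E_1)=\chi(v,v)^m\neq0$, a contradiction.
\end{proof}

\begin{lemma}\label{positive}
Assume $(\hb_1)$ and $(\hb_2)$. Let $\sigma$ be generic and near $\sigma_0$, and assume {\rm(R1)}. Then $\lambda_w$ and $\lambda_v$ are nef, each of $\alpha$ and $\beta$ is surjective with isomorphic fibres, and {\rm(R3)} holds.
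\end{lemma}
\begin{proof}
The objects of $M$ and $N$ are $\sigma_0$-semistable. By the definition of $Z_0$, the classes $\lambda_w$ and $\lambda_v$ are positive multiples of the divisor classes attached to $\sigma_0$ by Bayer and Macr\`\i. By their Positivity Lemma \cite{BM} these classes are nef, and they have degree zero on a curve only if two general members of it are S-equivalent for $\sigma_0$.

For the rest we may assume $J\neq0$. Then $X$ is abelian, bielliptic, or the projectivization of a semistable bundle on an elliptic curve. In each case $\operatorname{Aut}^0(X)$ acts transitively on $\Alb(X)$. By Rosenlicht's theorem so does its connected centre. Let $G$ be the product of this centre with $\Pic^0(X)$. It acts on $M$, and $\alpha(gE)=\alpha(E)+\tau_v(g)$ for a homomorphism $\tau_v:G\to J$. In suitable coordinates the differential of $\tau_v$ sends $a\in H^1(\mo_X)$ and a vector field $\partial$ to
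\[(r_va+\partial\lrcorner c_1(v),\ a\wedge c_1(v)+\partial\lrcorner\ch_2(v))\in H^1(\mo_X)\oplus H^2(\Omega^1_X).\]
On the kernel of the first component, the second is $-\Delta(v)/2r_v$ times the action of $\partial$ on $\Alb(X)$. As $\Delta(v)\geq v^2>0$, the map $\tau_v$ is surjective. The same argument applies to $\tau_w$ if $r_w>0$. If $r_w=0$, use hard Lefschetz for $c_1(w)$ instead.

From $\Theta(gE,gQ)=\Theta(E,Q)$ and (\ref{box}) we get
\begin{equation}\label{homog}
g^*\lambda_w\simeq\lambda_w\otimes\Pi(\alpha,\tau_w(g))^{-1}.
\end{equation}
So $\cV$ is zero or a semihomogeneous vector bundle. In the second case its slope $\mu=c_1(\cV)/\rk\cV$ is nondegenerate, because $\tau_w$ is surjective. A closed $G$-orbit in the good moduli space of $M$ is an abelian variety mapping onto $J$. By (\ref{homog}) the class of $\lambda_w$ on this orbit is the pull back of $\mu$. Hence $\mu$ is nef, and so it is ample. A semihomogeneous bundle with ample slope has no higher cohomology \cite{Mu}. This gives (R3) for $\cV$, and $\cW$ is treated in the same way.
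\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtwo}]
Lemma \ref{bayer} and Proposition \ref{ineq} give $(\ha_1)$ and $(\ha_2)$. By Lemma \ref{positive} and Theorem \ref{thmone}, we have to check (R1), (R2) and $(\ha_3)$.

In case (1), Lemma \ref{smooth} gives (R1) and (R2). The complex $\RHom(Q,E)$ lies in degrees $1$ and $2$, and $\chi(w,v)=K.\delta<0$. So $\Ext^1(Q,E)\neq0$ for all pairs, and $(\ha_3)$ holds.

If $K\equiv0$, then $\Ext^1(Q,E)\neq0$ exactly when $\theta(E,Q\otimes K)=0$. So $(\ha_3)$ holds as soon as $\lambda_w$ and $\lambda_v$ are not numerically trivial on the fibres of $\alpha$ and $\beta$.

In case (2) we use the following facts \cite{BM,MYY,Yo}. The moduli space of $M$ is a connected smooth projective symplectic variety of dimension $v^2+2$. The fibres of $\alpha$ are irreducible symplectic of positive dimension, and $\lambda_w$ has Beauville--Bogomolov square $w^2>0$ on them. In the abelian case the moduli space has an \'etale cover by the product of a fibre with $G$. The class $\lambda_w$ is nef, and it is ample on $G$ by the proof of Lemma \ref{positive}. So it is big on the fibres and on $M$. Since $\Ext^2(E,E)=\C$ by the trace and the obstructions vanish, we have $\pi_1(\mo_\cM)=\mo_M$ and $\pi_j=0$ for $j>1$. Then (R2) is Kawamata--Viehweg vanishing.

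In case (3), let $\pi:\tilde X\to X$ be the canonical cover. A stable $E$ has $\Ext^2(E,E)\neq0$ only if $E\simeq E\otimes K$. Then $E=\pi_*F$ for a simple object $F$ \cite{BrM}, of class $f$ say. For a covering transformation $g$, the class $f-g^*f$ has rank zero and degree zero with respect to an invariant polarization. By the Hodge index theorem its square is $\leq0$, that is, $-\chi(g^*f,f)\geq f^2$. Summing over $g$ gives $v^2\geq(\deg\pi)f^2$. So these $E$ form a stack of dimension at most
\[f^2+1\leq\hf v^2+1\leq v^2-2.\]
Thus the stable locus has the expected dimension $v^2$ and is smooth in codimension one. This applies to every positive multiple of the primitive class of $v$. Between stable objects of the same phase $\dim\Ext^2\leq1$. So the objects with stable factors of classes $v_1,\dots,v_l$, where $l\geq2$, form a stack of dimension at most
\[\sum_jv_j^2+\sum_{j<k}\big(1-\chi(v_j,v_k)\big)\leq v^2-5.\]
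Hence $\cM=M$ is a normal local complete intersection, and stable objects are dense in it. As $M$ is connected, (R1) and (R2) follow. The fibres of $\alpha$ have positive dimension and contain $\sigma_0$-stable objects. By the Positivity Lemma, $\lambda_w$ is not numerically trivial on them. In both cases $N$ is treated in the same way.
\end{proof}

\begin{rem}
Let $X$ be a curve of genus at least two, with slope stability, and let $v,w$ have positive rank. Then $(\ha_1)$, {\rm(R1)} and {\rm(R2)} are standard. The numbers $\chi(v,v)$, $\chi(w,w)$ and $\chi(w,v)$ are negative. Every numerical class is of the form $y=sv+tw$, and
\[\chi(y,v+w-y)=s(1-s)\chi(v,v)+t(1-t)\chi(w,w)+t(1-s)\chi(w,v).\]
This gives $(\ha_2)$, and $\chi(w,v)<0$ gives $(\ha_3)$. The proof of Lemma \ref{positive} with $G=\Pic^0(X)$ gives {\rm(R3)}. So Theorem \ref{thmone} contains the theorem of \cite{Bel,MO1}.
\end{rem}

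\section{Sheaves of dimension one.}
We keep the hypotheses of Theorem \ref{thmthree}, and take $v=c^r_n$ and $w=u$. Then $\delta=rL$. Let $B_0$ be the orthogonal projection of $K/2$ to $L^\perp$. For a class $x$ of rank $\rho$ we have
\[-\chi(x,u)=L.c_1,\qquad-\chi(v,x)/r=-\ch_2+\hf K.c_1+(n/r-1)\rho.\]
Comparing with $Z_{B_0,tL}$, we see that $(\hb_2)$ is equivalent to (\ref{bound}), and that $\sigma_0=\sigma_{B_0,t_0L}$ with
\[\hf t_0^2L^2=n/r-1+\hf B_0^2.\]
In particular $n>r$, so $v^2=2rn-r^2>0$. Fix an integral curve $C\in|L|$ and a line bundle $F$ on $C$ with $H^0(F)=H^1(F)=0$.

\begin{lemma}\label{Fstable}
$F$ is $\sigma_{B_0,tL}$-stable for all $t>0$.
\end{lemma}
\begin{proof}
Let $I$ be the ideal of $n$ points outside $C$, and let $E$ be the derived dual of $\mo_X^{r-1}\oplus I$. Then $E\in\cP_0(0)$ and $\RHom(E,F)=0$. Suppose that the first Harder--Narasimhan factor $F'$ of $F\in\cP_0(0,1]$ has phase greater than $\hf$. Then $\chi(E,F')>0$, so $\Hom(E,F')\neq0$ by $(\ha_1)$. This space injects into $\Hom(E,F)=0$, since $F/F'$ has phases less than $1$. So $F$ is semistable at $t_0$.

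Varying $(r,n)$, we get semistability for a dense set of $t>0$, hence for all $t>0$. A subobject of the same phase must then have rank zero, or it would destabilize $F$ at a nearby $t$. Such a subobject is a subsheaf, and it equals $F$ because $C$ is integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmthree}]
Fix $t_1\gg t_0$, so that the $\sigma_{B_0,t_1L}$-semistable objects of class $u$ are the semistable sheaves. Choose a very general $(B,H)$ near $(B_0,L)$, with $H$ in the given chamber and $B.H$ positive and very small. Put $\sigma_t=\sigma_{B,tH}$, and let $N_t$ be the stack of $\sigma_t$-semistable objects of class $u$. Then $F$ is stable for all $t\in[t_0,t_1]$, and the only classes of rank zero with the phase of $u$ are multiples of $u$.

We apply Theorem \ref{thmtwo} to $\sigma_{t_0}$. For the class $v$ it lies just beyond the vertical wall $B.H=0$. The chamber just before that wall is the Gieseker chamber, and the derived dual exchanges the two sides (see \cite[\S6]{MS}). So $M$ consists of the duals of the Gieseker $H$-semistable sheaves of class $c^r_n$.

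Such sheaves exist. Indeed the stack of slope semistable sheaves is nonempty, and it is smooth because $K.H<0$. As $H$ is generic, a member which is not slope stable is an extension of slope semistable sheaves of classes $c^{r_1}_{n_1}$ and $c^{r_2}_{n_2}$, with $n_1,n_2\geq0$. These have codimension at least $r_1n_2+r_2n_1-r_1r_2$, which is positive since $n>r$. We conclude that
\begin{equation}\label{last}
H^0(M_H(c^r_n),\lambda_u)^\vee\to H^0(N_{t_0},\lambda_v)
\end{equation}
is an isomorphism.

Now let $t\in(t_0,t_1)$ be a wall for $u$. By Lemma \ref{bayer} there is no $\Ext^2$ between $\sigma_t$-semistable objects with the phase of $u$, so $N_t$ is smooth. An object of $N_t\setminus N_{t+\varepsilon}$ has a subobject $A$ of the same phase and of rank $-\rho<0$, with quotient $A'$. Such objects have codimension at least $-\chi(A,A')$. By (\ref{alt}),
\[\chi(A,A')-\chi(A',A)=\rho\,K.L\leq-2.\]

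Let $\chi^s(x,x')=\chi(x,x')+\chi(x',x)$. The object $F$ is stable and has larger mass than $A$ and $A'$, so there are no nonzero maps between $F$ and these objects. Hence $\chi^s(u,A)\leq0$ and $\chi^s(u,A')\leq0$. We can thus write $[A]=ku+e$, with $\chi^s(u,e)=0$ and $0\leq k\leq1$. The plane spanned by $u$ and $e$ meets the kernel of the central charge, so $\chi^s(e,e)>0$ by (\ref{kerpos}). Therefore
\[\chi^s(A,A')=k(1-k)\chi^s(u,u)-\chi^s(e,e)<0.\]
Adding the two inequalities gives $-\chi(A,A')\geq2$. So sections of $\lambda_v$ on $N_{t+\varepsilon}$ extend to $N_t$ and restrict to $N_{t-\varepsilon}$. Both $N_{t\pm\varepsilon}$ are irreducible by Lemma \ref{smooth} and contain $F$, so this map on sections is injective.

The stack $N_{t_1}$ is smooth and irreducible, consists of semistable sheaves, and dominates $M(u)^\circ$. We obtain an injection
\[H^0(M(u)^\circ,\lambda_{c^r_n})\hookrightarrow H^0(N_{t_0},\lambda_v)\]
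which preserves theta sections. The isomorphism (\ref{last}) is the composite of the map in the theorem with this injection. Hence both are isomorphisms.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abe} T. Abe, \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces.} Duke Math. J. 155 (2010), 577--620.
\bibitem{AHH} J. Alper, D. Halpern-Leistner, J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks.} Invent. Math. 234 (2023).
\bibitem{BLM} A. Bayer, M. Lahoz, E. Macr\`\i, H. Nuer, A. Perry, P. Stellari, \emph{Stability conditions in families.} Publ. Math. IH\'ES 133 (2021).
\bibitem{BM} A. Bayer, E. Macr\`\i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces.} J. Amer. Math. Soc. 27 (2014).
\bibitem{BMS} A. Bayer, E. Macr\`\i, P. Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds.} Invent. Math. 206 (2016).
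\bibitem{Bel} P. Belkale, \emph{The strange duality conjecture for generic curves.} J. Amer. Math. Soc. 21 (2008).
\bibitem{BGJ} A. Bertram, T. Goller, D. Johnson, \emph{Le Potier's strange duality, quot schemes, and multiple point formulas for del Pezzo surfaces.} arXiv:1610.04185.
\bibitem{BMOY} B. Bolognese, A. Marian, D. Oprea, K. Yoshioka, \emph{On the strange duality conjecture for abelian surfaces II.} J. Algebraic Geom. 26 (2017).
\bibitem{BrM} T. Bridgeland, A. Maciocia, \emph{Fourier--Mukai transforms for quotient varieties.} J. Geom. Phys. 122 (2017).
\bibitem{Dan} G. Danila, \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif.} Bull. Soc. Math. France 130 (2002), 1--33.
\bibitem{DSW} H. Derksen, A. Schofield, J. Weyman, \emph{On the number of subrepresentations of a general quiver representation.} J. London Math. Soc. 76 (2007).
\bibitem{GR} D. Gaitsgory, N. Rozenblyum, \emph{A study in derived algebraic geometry, Volume II.} Amer. Math. Soc., 2017.
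\bibitem{GY} L. G\"ottsche, Y. Yuan, \emph{Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality.} arXiv:1512.06648.
\bibitem{HL} D. Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture.} arXiv:2010.01127.
\bibitem{KLS} D. Kaledin, M. Lehn, C. Sorger, \emph{Singular symplectic moduli spaces.} Invent. Math. 164 (2006).
\bibitem{LZ} C. Li, X. Zhao, \emph{Smoothness and Poisson structures of Bridgeland moduli spaces on Poisson surfaces.} Math. Z. 291 (2019).
\bibitem{Lu} J. Lurie, \emph{Spectral algebraic geometry.} Book draft, 2018.
\bibitem{MS} E. Macr\`\i, B. Schmidt, \emph{Lectures on Bridgeland stability.} In: Moduli of curves, Springer, 2017.
\bibitem{MO1} A. Marian, D. Oprea, \emph{The level-rank duality for non-abelian theta functions.} Invent. Math. 168 (2007).
\bibitem{MO2} A. Marian, D. Oprea, \emph{Generic strange duality for K3 surfaces}, with an appendix by K. Yoshioka. Duke Math. J. 162 (2013).
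\bibitem{MYY} H. Minamide, S. Yanagida, K. Yoshioka, \emph{Some moduli spaces of Bridgeland's stability conditions.} Int. Math. Res. Not. (2014).
\bibitem{Moz} S. Mozgovoy, \emph{Wall-crossing structures on surfaces.} arXiv:2201.08797.
\bibitem{Mu} S. Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety.} J. Math. Kyoto Univ. 18 (1978).
\bibitem{Nu} H. Nuer, \emph{Stable sheaves on bielliptic surfaces: from the classical to the modern.} arXiv:2107.13370.
\bibitem{NY} H. Nuer, K. Yoshioka, \emph{MMP via wall-crossing for moduli spaces of stable sheaves on an Enriques surface.} arXiv:1901.04848.
\bibitem{OG} K. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results.} Invent. Math. 123 (1996).
\bibitem{Po} M. Popa, \emph{Verlinde bundles and generalized theta linear series.} Trans. Amer. Math. Soc. 354 (2002).
\bibitem{Te} C. Teleman, \emph{The quantization conjecture revisited.} Ann. of Math. 152 (2000).
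\bibitem{Yo} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces.} Math. Ann. 321 (2001).
\bibitem{Y0} Y. Yuan, \emph{Estimates of sections of determinant line bundles on Moduli spaces of pure sheaves on algebraic surfaces.} arXiv preprint, October 2010.
\bibitem{Y1} Y. Yuan, \emph{Strange duality on rational surfaces.} arXiv:1604.05509.
\bibitem{Y2} Y. Yuan, \emph{Strange duality on $\mathbb P^2$ via quiver representations.} arXiv:1807.09172.
\end{thebibliography}
\end{document}
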